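\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\US}{\mathbb{S}}
\newcommand{\UH}{\mathbb{H}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\code}{code}
\DeclareMathOperator{\rd}{read}
\DeclareMathOperator{\pop}{pop}
\DeclareMathOperator{\push}{push}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Topological Entropy of Polynomial Flows is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Topological entropy is the standard measure of chaos in a dynamical system.
Milnor asked whether the entropy of an explicitly given system can always be computed to a prescribed accuracy.
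Negative answers are known for cellular automata and piecewise affine maps, but they depend on case distinctions that an analytic system cannot make.
We give a negative answer for polynomial differential equations, and we determine which values occur.
For every $n\ge16$, the entropies of polynomial vector fields with rational coefficients on the sphere $\US^n$ are exactly the nonnegative upper semicomputable numbers.
Each of these numbers is also the entropy of a quadratic vector field on a trapping region.
The proof uses the monodromy of a linear differential equation to run a stack machine without error, at one step per period.
\end{abstract}

\section{Introduction}\label{sec:intro}
Many standard models of chaos, such as the Lorenz system, are polynomial differential equations with rational coefficients.
Their complexity is measured by topological entropy, and much work in rigorous numerics goes into bounding it.
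Since such a model is a finite list of integers, one may hope that the bounds can be made as tight as we like.
\citet{milnor} asked whether this is possible in principle: given an explicit dynamical system and $\varepsilon>0$, can its entropy be computed with error at most $\varepsilon$?

The answer is no for cellular automata \citep{hkc}, piecewise affine maps \citep{koiran}, multi-tape Turing machines \citep{delvenne}, and maps specified by arbitrary algorithms \citep{ghrs}.
For multidimensional shifts of finite type, \citet{hm} showed that the entropies are exactly the nonnegative upper semicomputable numbers.
All of these systems can apply different rules on different open sets, which a polynomial cannot do.
For polynomial vector fields, stability was recently shown to be undecidable \citep{korda,sll}.
Such theorems do not settle Milnor's question, because a number may be computable to every accuracy even though its sign is undecidable.
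To our knowledge, the question has remained open for polynomial flows.

In this paper we answer it.
Every nonnegative upper semicomputable number is the entropy of a polynomial vector field with rational coefficients on $\US^{16}$ (Theorem~\ref{thm:main}), and no other number is (Theorem~\ref{thm:converse}).
In particular, there is a single vector field whose entropy is not a computable number (Corollary~\ref{cor:single}).
The same values occur for quadratic vector fields (Theorem~\ref{thm:quadratic}).

Our plan comes from \citet{afp}, who proved that replicator dynamics is Turing complete.
They take a polynomial flow on a sphere that simulates a Turing machine \citep{gcb,cmp} and embed it, with no approximation, in a rigid class of systems by treating monomials as new variables.
We also simulate a machine, move it to a sphere and lift it by monomials.
However, that simulation cannot be reused.
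Its computations drift to a fixed point, while entropy sees only recurrent orbits.
We need computations that recur, that keep a constant speed, and that leave no other source of entropy in the phase space.

The main new ingredient is a way to make exact case distinctions.
The analytic continuation of a solution of a linear differential equation depends only on the homotopy class of the path followed.
We let a horseshoe choose the paths and let the resulting monodromy push and pop symbols on stacks.
The horseshoe need only be built approximately, and yet the stack operations are exact.
Orbits that make an illegal choice are then sent to infinity, so that they carry no entropy.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomial Flows}\label{subsec:poly}
Throughout, \emph{polynomial} means polynomial with rational coefficients.
We identify $\C$ with $\R^2$, and $\T=\R/2\pi\Z$ with the unit circle.
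A \emph{polynomial vector field} on a product of Euclidean spaces and unit spheres is a tangent field that is the restriction of a polynomial map of the ambient space.
A solution is \emph{complete} if it is defined for all $t\in\R$.

We use the compactification of \citet{cmp}.
Let $V$ be a polynomial vector field of degree at most $d$ on $\R^n$, where $d\ge1$, and put
\begin{equation}\label{eq:g}
g(x)=(1+|x|^2)^{-d}.
\end{equation}
Identify $\R^n$ with $\US^n\setminus\{\infty\}$ by $x=\xi/(1-\eta)$, where $|\xi|^2+\eta^2=1$.
Then $g=((1-\eta)/2)^d$, the function $\tilde V=gV(\xi/(1-\eta))$ is polynomial in $(\xi,\eta)$, and the field $gV$ becomes
\[
\dot\xi=(1-\eta)\tilde V-(\xi\cdot\tilde V)\xi,\qquad \dot\eta=(1-\eta)\,\xi\cdot\tilde V .
\]
Thus $gV$ extends to a polynomial vector field on $\US^n$ that vanishes at $\infty$.
The same holds for fields on $\T\times\R^n$, where $d$ bounds the degree in $x$; the extension then vanishes on $\T\times\{\infty\}$.

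\subsection{Topological Entropy}\label{subsec:entropy}
Let $f$ be a continuous self-map of a compact metric space.
A set is \emph{$(T,\varepsilon)$-separated} if any two of its points are more than $\varepsilon$ apart after some number $t<T$ of iterations.
The \emph{entropy} $h(f)$ is the supremum over $\varepsilon>0$ of the exponential growth rate, in $T$, of the largest size of such a set.
For a vector field $V$ and a compact forward invariant set $K$, we write $h(V|K)$ for the entropy of the time-one map on $K$, and $h(V)$ if $K$ is the whole space.
We need three classical facts; see \citet{walters} for background.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} \emph{Variational principle and recurrence.}
The number $h(V|K)$ is the supremum of the entropies of the ergodic invariant probability measures on $K$.
Each such measure is carried by complete solutions in $K$ that are recurrent in both time directions.
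\item\label{E2} \emph{Factors} \citep[Theorem 17]{bowen71}.
Let $f'$ be a factor of $f$.
Suppose that, for each $\varepsilon$, the size of $(T,\varepsilon)$-separated subsets of a fibre grows subexponentially in $T$.
Then $h(f)=h(f')$.
This applies when the fibres lie in a bounded interval or a circle and $f$ preserves their order.
Indeed, at each time only $O(1/\varepsilon)$ pairs of neighbouring points can be $\varepsilon$ apart, so the size is $O(T/\varepsilon)$.
\item\label{E3} \emph{Time changes} \citep{abramov,totoki}.
Let $s>0$ be smooth near a compact invariant set.
Then $\mu\mapsto s^{-1}\mu/\int s^{-1}d\mu$ is a bijection from the ergodic measures of $V$ on that set to those of $sV$, and it divides entropy by $\int s^{-1}d\mu$.
In particular, multiplying a field by a constant $c>0$ multiplies its entropy by $c$.
\end{enumerate}

\subsection{Computable Numbers and Stack Machines}\label{subsec:machines}
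A real number is \emph{upper semicomputable} if it is the infimum of a computable sequence of rationals, and \emph{lower semicomputable} if it is the supremum of one.
It is \emph{computable} if it is both; equivalently, an algorithm approximates it to any requested accuracy.
Upper semicomputability is preserved under multiplication by a positive computable number.

\begin{definition}\label{def:machine}
A \emph{machine with $r$ stacks} is a finite directed multigraph in which each edge $e$ carries finite binary words $\pop_j(e)$ and $\push_j(e)$, for $j=1,\dots,r$.
A stack holds an infinite binary sequence.
The edge $e$ may be executed if each stack $j$ begins with $\pop_j(e)$, and executing it replaces that prefix by $\push_j(e)$.
A finite or bi-infinite path is \emph{legal} if stack contents can be assigned to all of its times so that each edge is executed in turn.
\end{definition}

By compactness, a bi-infinite path is legal exactly when its finite subpaths are.
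The legal bi-infinite paths therefore form a subshift $\Sigma$.
If $\Sigma$ is nonempty and $N(T)$ is the number of legal paths of length $T$, then
\begin{equation}\label{eq:growth}
h(\Sigma)=\lim_{T\to\infty}\tfrac1T\log N(T).
\end{equation}
The limit exists by submultiplicativity, and it is clearly at least $h(\Sigma)$.
For the reverse inequality, fix $n$.
By compactness there is $p$ such that the central $n$ edges of any legal path of length $n+2p$ occur in $\Sigma$.
So, apart from a bounded number of edges at its ends, a legal path is a concatenation of words of length $n$ that occur in $\Sigma$.
Now let $T\to\infty$ and then $n\to\infty$.

\section{Polynomial Flows with Prescribed Entropy}\label{sec:main}
We first construct a machine with a given entropy and embed it in a polynomial flow on a noncompact space (\S\ref{subsec:embed}).
We then move the flow to a sphere while keeping track of its entropy (\S\ref{subsec:sphere}).

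\subsection{Stack Machines and Error-Free Embeddings}\label{subsec:embed}
The computability theory we need is contained in the following statement.

\begin{proposition}\label{prop:machine}
Let $\alpha\in(0,1)$ be upper semicomputable.
For every sufficiently large integer $m$, there is a machine with four stacks such that $h(\Sigma)=\alpha m\log 2/10$.
\end{proposition}

The machine stores a real number, checks it against better and better upper bounds for $\alpha$, and makes free choices at a rate proportional to it.
The proof is in Appendix~\ref{a:machine}.
As in \citet{hooper}, the difficulty is that all stack contents must be considered, including those that no properly started computation would produce.

To embed a machine we represent stack operations by affine maps, following \citet{moore}, and we obtain these maps as monodromy.
Driving a monodromy representation by a hyperbolic flow is a familiar device in foliation theory \citep{bgv}.
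Consider the equation
\begin{equation}\label{eq:linear}
(\zeta^2-1)\frac{dx}{d\zeta}=2i\zeta x+1 .
\end{equation}
Identify each solution on the upper half-plane $\UH$ with its value at $\zeta=i$.
Continuing a solution once counterclockwise around $-1$, respectively $+1$, defines a map $f_0$, respectively $f_1$, of $\C$.

\begin{lemma}\label{lem:monodromy}
Both $f_0$ and $f_1$ have the form $x\mapsto e^{-2\pi}x+\mathrm{const}$.
There is a closed disc $D$ such that $f_0(D)$ and $f_1(D)$ are disjoint subsets of the interior of $D$.
\end{lemma}
\begin{proof}
Two solutions differ by a multiple of $(\zeta^2-1)^i$, which each loop multiplies by $e^{-2\pi}$.
This proves the first claim.

Let $p_0,p_1$ be the fixed points of $f_0,f_1$.
If $p_0=p_1$, then some solution $x$ is single-valued on $\C\setminus\{\pm1\}$.
At each of $\pm1$ the equation has a regular singularity with exponent $i\notin\Z$, so it has a holomorphic local solution, and all other local solutions are multivalued.
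Hence $x$ is entire.
Gronwall's inequality along rays shows that $x$ grows polynomially, so it is a nonzero polynomial over $\C$.
Comparing leading coefficients in \eqref{eq:linear} gives $\deg x=2i$, which is absurd.
Thus $p_0\ne p_1$.

Let $D$ have centre $(p_0+p_1)/2$ and radius $\rho=|p_0-p_1|$.
Then $f_b(D)$ lies within distance $\frac32e^{-2\pi}\rho<\rho/4$ of $p_b$, which proves the second claim.
\end{proof}

For a binary word $u=u_1\cdots u_k$, put $f_u=f_{u_1}\circ\cdots\circ f_{u_k}$.
For an infinite sequence $s$, let $\code(s)$ be the unique point of $\bigcap_k f_{s_1\cdots s_k}(D)$.
Conversely, for $x\in D$, the words $u$ with $x\in f_u(D)$ are the prefixes of a single finite or infinite sequence.
Let $\rd(x)$ be that sequence, padded with zeros if it is finite.
The map $\code$ is continuous, and for every word $u$,
\begin{equation}\label{eq:code}
\code(us)=f_u(\code(s))\in\operatorname{int}f_u(D),\qquad \rd(f_u(x))=u\rd(x)\quad(x\in D).
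\end{equation}

Two more lemmas are needed.
The first supplies a horseshoe that follows prescribed loops.
The second removes every orbit that strays from a given invariant set.
They are proved in Appendices~\ref{a:horseshoe} and~\ref{a:guard}.

\begin{lemma}\label{lem:horseshoe}
Let $P\subset\Z$ be finite, and put $\Pi(z)=\prod_{p\in P}(z-p)$.
Consider a finite directed multigraph and, for each edge $e$, a homotopy class $\ell_e$ of paths in $\C\setminus P$ with endpoints free in $\UH$.
There are a polynomial $w:\T\times\C\to\C$ and disjoint compact rectangles $R_e\subset\UH$ such that the equation $\dot z=\Pi(z)w(t,z)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item A solution with $z(0)\in R_e$ exists on $[0,2\pi]$, and on this interval it is a path in the class $\ell_e$.
\item Given edges $(e_n)_{n\in\Z}$, there is a solution with $z(2\pi n)\in R_{e_n}$ for all $n$ if and only if $(e_n)$ is a path.
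In that case the solution is unique, it satisfies $z(2\pi n)\in\operatorname{int}R_{e_n}$, and $z(0)$ depends continuously on $(e_n)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:guard}
Let $Y_0$ be a polynomial vector field on $\T\times\R^k$.
Let $K_0$ be a compact union of complete solutions, and let $U$ be an open neighbourhood of $K_0$.
There is a polynomial $G:\T\times\R^k\to\R$ such that, after adjoining the equation $\dot y=y^2+G$ to $Y_0$, the complete solutions fill a compact set.
The projection of this set to $\T\times\R^k$ contains $K_0$ and is contained in $U$.
\end{lemma}

Together, these lemmas give an exact simulation.

\begin{proposition}\label{prop:embed}
Consider a machine with $r$ stacks and $\Sigma\ne\emptyset$.
There is a polynomial vector field $Y$ on $\T\times\R^{2r+3}$, whose first component is $\dot\varphi=1$, such that the complete solutions of $Y$ fill a compact set $K$ and
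\[
h(Y|K)=h(\Sigma)/2\pi .
\]
\end{proposition}
\begin{proof}
We assign a copy of \eqref{eq:linear} to each stack, drive all copies by one horseshoe, and use Lemma~\ref{lem:guard} to discard the illegal paths.

Put $\zeta_j=z-4j$ and $P=\{4j\pm1:1\le j\le r\}$.
Stack $j$ uses equation \eqref{eq:linear} in the variable $\zeta_j$.
The standard loops from $\UH$ around $4j-1$ and $4j+1$ act on its solutions as $f_0$ and $f_1$, and the standard loops around the other points of $P$ act trivially.
Concatenating these loops and their inverses, choose for each edge $e$ a class $\ell_e$ that acts on stack $j$ as
\begin{equation}\label{eq:step}
f_{\push_j(e)}\circ f_{\pop_j(e)}^{-1},\qquad j=1,\dots,r .
\end{equation}
Take $w$ and $R_e$ from Lemma~\ref{lem:horseshoe}, and define $Y_0$ on $\T\times\C\times\C^r$ by
\[
\dot\varphi=1,\qquad \dot z=\Pi(z)\,w(\varphi,z),\qquad
\dot x_j=(2i\zeta_jx_j+1)\,\frac{\Pi(z)}{\zeta_j^2-1}\,w(\varphi,z).
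\]
This field is polynomial, because $\zeta_j^2-1$ divides $\Pi$.
Off $P$, the last equation says that $x_j$ is the continuation of a solution of \eqref{eq:linear} along the path $z(t)$.

For $z\in\UH$, let $\hat x_j$ be the value at $i$ of the solution on $\UH$ that passes through $(\zeta_j,x_j)$.
Then $(z,\hat x)$ is a system of coordinates on $\UH\times\C^r$.
By Lemma~\ref{lem:horseshoe}(i), if $\varphi=0$ and $z\in R_e$, then one period later $\hat x_j$ has been transformed exactly by \eqref{eq:step}.

Consider a legal bi-infinite path $(e_n)$, together with stack contents $s_{j,n}$ that witness its legality.
Lemma~\ref{lem:horseshoe}(ii) and \eqref{eq:code} give a complete solution with
\[
\varphi(0)=0,\qquad z(2\pi n)\in\operatorname{int}R_{e_n},\qquad \hat x_j(2\pi n)=\code(s_{j,n}).
\]
The space of these data is compact and the solution depends continuously on them.
Hence these solutions fill a compact set $K_0$.
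In the section $\{\varphi=0\}$, define
\[
B=\bigcup_e\bigl\{z\in R_e,\ \hat x_j\in f_{\pop_j(e)}(D)\text{ for all }j\bigr\}.
\]
By \eqref{eq:code}, the set $K_0\cap\{\varphi=0\}$ lies in the interior of $B$ relative to the section.
So $U=\{\varphi\ne0\}\cup\operatorname{int}B$ is an open neighbourhood of $K_0$.
Apply Lemma~\ref{lem:guard}, and call the resulting field $Y$ and the resulting compact set $K$.

A complete solution of $Y$ passes through $B$ whenever $\varphi=0$.
Its itinerary $(e_n)$ through the rectangles is a path, by Lemma~\ref{lem:horseshoe}(ii).
By \eqref{eq:code} and \eqref{eq:step}, the stack contents $\rd(\hat x_j(2\pi n))$ show that this path is legal.
Every legal path occurs, because the projection of $K$ contains $K_0$.
Thus the itinerary map exhibits $\Sigma$ as a factor of the return map on $K\cap\{\varphi=0\}$.

It remains to show that this factor loses no entropy.
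Forgetting $y$ loses none by \ref{E2}, since a scalar equation preserves order.
Now compare solutions of $Y_0$ that have the same itinerary and pass through $B$ at every return.
They have the same $z$.
At each return, the difference of their coordinates $\hat x_j$ is multiplied by a positive number that depends only on $j$ and the edge.
Hence, among the first $T$ returns, this difference is largest at a time $n_j$ that does not depend on the pair of solutions.
The map sending a solution to $(\hat x_j(2\pi n_j))_{j\le r}$ therefore takes a $(T,\varepsilon)$-separated set injectively to an $\varepsilon$-separated subset of $D^r$, in the maximum metric.
The size of such a subset is bounded independently of $T$.
By \ref{E2}, the return map has entropy $h(\Sigma)$.
The return time is the constant $2\pi$, and the result follows.
\end{proof}

\subsection{Every Upper Semicomputable Number is an Entropy}\label{subsec:sphere}
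Applying \S\ref{subsec:poly} directly to Proposition~\ref{prop:embed} would change the speed of the computation, and with it the entropy.
We prevent this by locking the computation to a second clock that is not slowed down.

\begin{theorem}\label{thm:main}
Let $n\ge16$ and let $\gamma\ge0$ be upper semicomputable.
There is a polynomial vector field on $\US^n$, with rational coefficients, whose topological entropy is $\gamma$.
\end{theorem}
\begin{proof}
For $\gamma=0$ take the zero field.
Otherwise it is enough, by \ref{E3}, to realize a positive rational multiple of $\gamma$.
We do so on $\T\times\R^{11}$, then on $\T^2\times\US^{11}$, and finally on $\US^n$.

Choose a positive rational $c$ such that $\alpha=20\pi c\gamma/\log2$ lies in $(0,1)$.
This number is upper semicomputable.
Propositions~\ref{prop:machine} and~\ref{prop:embed} give a field $Y$ on $\T\times\R^{11}$ whose complete solutions fill a compact set $K$, with
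\[
h(Y|K)=\frac{\alpha m\log2}{20\pi}=cm\gamma .
\]
Write the points of this space as $(\varphi,x)$, and define $g$ by \eqref{eq:g}.
A rational rescaling of $x$ does not change the degree, so we may assume that $g\ge9/10$ on $K$.
Add an angle $\psi$, and put
\[
s=g(x)\bigl(1+\tfrac12\sin(\psi-\varphi)\bigr),\qquad X=sY+\partial_\psi .
\]
By \S\ref{subsec:poly}, $X$ extends to a polynomial vector field on $M=\T^2\times\US^{11}$.

We claim that $h(X)=h(Y|K)$.
On $\T^2\times\{\infty\}$ the flow is a rotation and has zero entropy.
Consider any other orbit that is recurrent in both directions.
In each direction it spends infinite time in a compact set on which $s$ is bounded below by a positive constant.
Its projection to $\T\times\R^{11}$ is therefore a reparametrization of a complete solution of $Y$, and the orbit lies in $K\times\T$.
By \ref{E1}, $h(X)=h(X|K\times\T)$.

On $K\times\T$, the difference $\Delta=\psi-\varphi$ satisfies $\dot\Delta=1-s$.
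This is negative when $\sin\Delta=1$, since then $s\ge27/20$.
It is positive when $\sin\Delta=-1$, since then $s\le1/2$.
So a real lift of $\Delta$ stays bounded in forward time.
Now consider the field $X'=X/s=Y+s^{-1}\partial_\psi$, which has the same oriented orbits as $X$.
It extends $Y|K$ by orientation-preserving homeomorphisms of the circle, so \ref{E2} gives $h(X'|K\times\T)=h(Y|K)$.
Along $X'$ we have $\dot\varphi=1$ and $\dot\psi=s^{-1}$.
Since $\Delta$ is bounded, the ergodic theorem gives $\int s^{-1}d\mu=1$ for every ergodic measure $\mu$ of $X'$.
By \ref{E1} and \ref{E3}, $X$ and $X'$ have the same entropy on $K\times\T$.
This proves the claim.

Next, regard $M$ as the set $|p_1|=|p_2|=|p_3|=1$ in $\R^2\times\R^2\times\R^{12}=\R^{16}$.
Let $(X_1,X_2,X_3)$ be a polynomial map that restricts to $X$, and define a field $\bar X$ on $\R^{16}$ by
\begin{equation}\label{eq:bar}
\dot p_k=|p_1|^2|p_2|^2|p_3|^2\Bigl(|p_k|^2X_k-(p_k\cdot X_k)\,p_k\Bigr)+(1-|p_k|^2)\,p_k .
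\end{equation}
Then $\bar X=X$ on $M$, and everywhere
\begin{equation}\label{eq:radial}
\tfrac{d}{dt}|p_k|^2=2|p_k|^2(1-|p_k|^2).
\end{equation}
At a recurrent point, each $|p_k|$ is therefore $0$ or $1$.
If one of them is $0$, the point is an equilibrium.
So every recurrent point of $\bar X$ is an equilibrium or lies in $M$.

Finally, add $n-16$ coordinates satisfying $\dot v=-v$, and compactify to $\US^n$ as in \S\ref{subsec:poly}.
The recurrent points are now equilibria, including $\infty$, and points of $M\times\{0\}$.
The squared norm is $3$ on $M\times\{0\}$, so the time change there is the constant $4^{-d}$, where $d$ is the degree used in this last compactification.
By \ref{E1} and \ref{E3}, the resulting field has entropy $4^{-d}cm\gamma$.
\end{proof}

\section{Limits on Computing Entropy}\label{sec:limits}
Theorem~\ref{thm:main} cannot be extended to any other number.
We show this in \S\ref{subsec:above}, and then return to Milnor's question in \S\ref{subsec:implications}.

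\subsection{Approximation from Above}\label{subsec:above}
Let $h(f,\varepsilon)$ be the exponential growth rate of the least number of orbits that shadow every orbit, within $\varepsilon$, for $T$ steps.
\citet{bowen72} bounded $h(f)-h(f,\varepsilon)$ by the tail entropy at scale $\varepsilon$.
For analytic maps, the tail entropy was bounded by \citet{yomdin} in dimension two.
The general case is due to \citet{bn}, building on \citet{bly}.
Together these results give the following.

\begin{proposition}[\citealp{bowen72,bn}]\label{prop:tail}
Let $f$ be a real-analytic self-map of a compact real-analytic Riemannian manifold.
There is a constant $C$ such that, for all small $\varepsilon>0$,
\[
h(f)\le h(f,\varepsilon)+C\,\frac{\log|\log\varepsilon|}{|\log\varepsilon|}.
\]
\end{proposition}

The converse to Theorem~\ref{thm:main} is a routine consequence, and it completes the classification.

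\begin{theorem}\label{thm:converse}
For $n\ge16$, the topological entropies of polynomial vector fields with rational coefficients on $\US^n$ are exactly the nonnegative upper semicomputable numbers.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}, we only have to show that such an entropy is upper semicomputable.
The time-one map $f$ of the field is real-analytic and computable.
For each $j$, compute a finite cover $\mathcal U_j$ of $\US^n$ by rational open balls of diameter less than $2^{-j}$.
Let $N_{j,T}$ be the least number of sets of the form $\bigcap_{t<T}f^{-t}(U_t)$, with $U_t\in\mathcal U_j$, that cover $\US^n$.
Then
\[
h(f,2^{-j})\le\inf_T\tfrac1T\log N_{j,T}\le h(f).
\]
By Proposition~\ref{prop:tail}, there are integers $C'$ and $j_0$ such that
\[
h(f)=\inf_{j\ge j_0}\ \inf_T\Bigl(\tfrac1T\log N_{j,T}+C'\,\tfrac{\log j}{j}\Bigr).
\]
If finitely many effectively open sets cover the sphere, a finite search verifies this.
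So the true statements of the form $N_{j,T}\le N$ can be enumerated, and the displayed infimum is upper semicomputable.
\end{proof}

\subsection{Implications for the Numerical Study of Chaos}\label{subsec:implications}
Let $H\subset\{1,2,\dots\}$ be a computably enumerable set that is not decidable, such as the halting set.
The number $\sum_{k\notin H}4^{-k}$ is upper semicomputable.
It is not computable, since its digits decide $H$.

\begin{corollary}\label{cor:single}
There is a polynomial vector field $V$ on $\US^{16}$, with rational coefficients, whose topological entropy is not a computable number.
\end{corollary}

The obstruction is thus not caused by inexact knowledge of the coefficients, or by asking one algorithm to handle many systems.
The field is fixed and known exactly.
Weakening the goal does not help either.

\begin{corollary}\label{cor:error}
Let $V$ be as in Corollary~\ref{cor:single}.
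\begin{enumerate}[label=(\roman*)]
\item No algorithm computes, for every positive integer $k$, the entropy of $kV$ with additive error at most $1$.
\item For every algorithm that prints only valid rational lower bounds on $h(V)$, there is $\varepsilon>0$ such that all printed bounds are below $h(V)-\varepsilon$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), dividing the output by $k$ would approximate $h(V)$ within $1/k$.
If (ii) failed, then $h(V)$ would be lower semicomputable, and hence computable by Theorem~\ref{thm:converse}.
\end{proof}

Part (ii) applies to every method that certifies chaos by a finite computation, for example by verifying horseshoes in interval arithmetic.

\section{Quadratic Vector Fields}\label{sec:quadratic}
The degree of the fields above depends on the entropy to be realized.
We can trade degree for dimension by making each monomial a new variable, as \citet{afp} do with the transformation of \citet{bg}.
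For a reachability question it is enough to embed one invariant submanifold.
For entropy we must also rule out chaos off that submanifold, so we add damping.

\begin{theorem}\label{thm:quadratic}
Let $\gamma\ge0$ be upper semicomputable.
There are a vector field $Q$ of degree at most two on some $\R^N$, with rational coefficients, and a forward invariant semialgebraic set $\mathcal R$ homeomorphic to a closed $N$-ball, such that $h(Q|\mathcal R)=\gamma$.
\end{theorem}
\begin{proof}
We may assume $\gamma>0$, and again it is enough to realize a positive rational multiple of $\gamma$.
Let $\bar X$ be the field \eqref{eq:bar}, and let $d$ be its degree.
Introduce a variable $y_\beta$ for each multi-index $\beta\in\Z_{\ge0}^{16}$ with $1\le|\beta|\le d$.
Write $1_i$ for the $i$th unit multi-index, and put $x_i=y_{1_i}$ and $y_0=1$.
Replacing each monomial $x^\beta$ in $\bar X_i$ by $y_\beta$ gives an affine function $L_i(y)$.
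For each $\beta$, pick an index $\iota=\iota(\beta)$ with $\beta_\iota>0$.
For an integer $\kappa>0$, define $Q$ by
\[
\dot y_\beta=\sum_{i:\,\beta_i>0}\beta_i\,y_{\beta-1_i}L_i(y)-\kappa\bigl(y_\beta-x_\iota\,y_{\beta-1_\iota}\bigr).
\]
This field has degree at most two, and $\dot x_i=L_i(y)$.
The errors $E_\beta=y_\beta-x^\beta$ vanish identically for $|\beta|\le1$.
For $|\beta|\ge2$ they satisfy
\begin{equation}\label{eq:errors}
\dot E_\beta=-\kappa E_\beta+\kappa x_\iota E_{\beta-1_\iota}+\sum_{i:\,\beta_i>0}\beta_iL_i(y)E_{\beta-1_i}.
\end{equation}

Write $x=(p_1,p_2,p_3)$ as before.
For a rational $\delta\in(0,4^{-d}]$, let
\[
\mathcal R=\bigl\{|p_k|\le2\ \ (k=1,2,3),\quad |E_\beta|\le\delta4^{|\beta|}\ \ (2\le|\beta|\le d)\bigr\}.
\]
In the coordinates $(x,E)$ this is a product of balls and intervals.
Let $\Lambda$ bound all $|L_i|$ on $\mathcal R$, uniformly in $\delta$.
On the face $|E_\beta|=\delta4^{|\beta|}$, equation \eqref{eq:errors} gives
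\[
\tfrac{d}{dt}|E_\beta|\le|E_\beta|\bigl(-\kappa+\kappa/2+d\Lambda/4\bigr),
\]
which is negative if $\kappa>d\Lambda/2$.
On the face $|p_k|=2$, equation \eqref{eq:radial} gives $p_k\cdot\dot p_k=-12+O(\delta)$, which is negative for small $\delta$.
With these choices $\mathcal R$ is forward invariant.

A complete solution in $\mathcal R$ has $E=0$, by induction on $|\beta|$.
Indeed, once the lower errors vanish, \eqref{eq:errors} reads $\dot E_\beta=-\kappa E_\beta$, whose only solution bounded on $\R$ is zero.
On the invariant graph $\{E=0\}$, the field $Q$ is a copy of $\bar X$.
The recurrent points of $\bar X$ are equilibria or lie in $M$, and the graph over $M$ is contained in $\mathcal R$.
By \ref{E1}, $h(Q|\mathcal R)=h(X)=cm\gamma$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
The entropy of a polynomial flow with rational coefficients on a sphere can always be approximated from above.
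In dimension at least $16$, this is the only restriction on its value.
Polynomial differential equations therefore have the same entropies as multidimensional shifts of finite type.
Their time-one maps are finitely described real-analytic diffeomorphisms for which Milnor's question has a negative answer.

Three related questions are not settled here.
First, we have not tried to minimize the dimension, and we do not know the least dimension in which uncomputable entropy occurs.
Second, the time-one maps of our flows are not polynomial.
Continuation along paths has no obvious discrete counterpart, so our argument says nothing about polynomial maps.
Third, our computations occupy a set of volume zero.
Milnor also asked about measure-theoretic entropy, and treating the entropy of an invariant volume would require a simulation that succeeds on a set of positive measure.

\appendix

\section{Proof of Proposition~\ref{prop:machine}}\label{a:machine}
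The idea of storing a real number as a frequency along the levels of a binary counter is taken from \citet{hm}.
For a finite or infinite binary sequence $a$, put $\val(a)=\sum_{k\ge1}a_k2^{-k}$.
Let $(\alpha_s)$ be a computable nonincreasing sequence of rationals with limit $\alpha$.
Fix a deterministic one-tape Turing machine, the \emph{checker}, which is started with an infinite sequence $a$ on its tape and halts when it finds $s$ with $\val(a_1\cdots a_s)>\alpha_s$.
It halts if and only if $\val(a)>\alpha$.
We may assume that it never moves left of its first square.
In $k$ steps it inspects at most the first $k$ squares.

\paragraph{The machine.}
Stacks $L$ and $R$ hold \emph{cells} $(a,c)\in\{0,1\}^2$ and a marker $\triangleright$.
Stack $L'$ holds the checker's tape to the left of its head, and $R'$ holds the rest, so that one step of the checker is one edge.
All symbols are coded by binary blocks of a fixed length.
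Put $J=2^m$.
The machine has four modes, with no edges other than those listed.
\begin{description}
\item[Count.] Pop a cell $(a,c)$ from $R$.
If $c=1$, push $(a,0)$ on $L$ and stay in this mode.
If $c=0$, push $(a,1)$ on $L$ and enter Copy.
\item[Copy.] If the top of $L$ is a cell $(a,c)$, move it to $R$ and push $a$ on $R'$.
If it is $\triangleright$, leave it there and enter Check, with the checker in its initial state.
\item[Check.] Move a cell $(a,c)$ from $R$ to $L$ and perform one step of the checker; there is no edge if this step halts.
If $c=0$, stay in this mode.
If $c=1$, enter Return.
When $c=a=1$, the edge is present in $J$ parallel copies, and we call its use a \emph{choice}.
\item[Return.] If the top of $L$ is a cell, move it to $R$.
If it is $\triangleright$, leave it there and enter Count.
\end{description}

A \emph{round} begins whenever the machine is in Count with the top of $L$ equal to $\triangleright$, as it is after every transition from Return to Count.
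Suppose that $R$ then holds the cells $(a_1,c_1),(a_2,c_2),\dots$, and let the \emph{level} $k$ be the least index with $c_k=0$.
The round increments the binary counter $c$ and runs the checker for $k$ steps on a fresh copy of $a_1\cdots a_k$.
If the checker does not halt, the round ends after $4k+2$ steps, leaves $a$ unchanged, and contains $a_k$ choices.
The earlier contents of $L'$ and $R'$ play no role.

The level is $k$ for exactly one residue class of the counter modulo $2^k$, and it exceeds $k$ for exactly one.
So among any $n$ consecutive rounds, the number with level $k$, and the number with level above $k$, each differ from $n2^{-k}$ by at most $1$.
Note also that $\sum_{k\ge1}(4k+2)2^{-k}=10$.

\paragraph{Lower bound.}
Start a round with $c=0$ and $\val(a)=\alpha$.
The checker never halts, so there are arbitrarily long legal paths and $\Sigma\ne\emptyset$.
The first $2^K-1$ rounds include exactly $2^{K-k}$ rounds of each level $k\le K$.
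They take $(10+o(1))2^K$ steps and contain $(\alpha+o(1))2^K$ choices.
By \eqref{eq:growth}, $h(\Sigma)\ge(\alpha/10)\log J$.

\paragraph{Upper bound.}
Let $\Delta$ be the largest out-degree when parallel choice edges are counted once.
It does not depend on $m$.
Take $m$ so large that $J^{\alpha/10}\ge\max(4,\Delta)$.
Fix $\varepsilon\in(0,1)$, and put $\beta=(\alpha+\varepsilon)/(10-\varepsilon)>\alpha/10$.
Below, $C$ denotes constants that depend only on the machine and $\varepsilon$.

Split a legal path of length $T$ just after its first transition from Return to Count.
Let the two parts have lengths $t$ and $T'=T-t$, with $t=T$ if there is no such transition.
The first part contains at most one choice, because a choice leads to Return.
There are thus at most $C\Delta^t\le CJ^{\beta t}$ possibilities for it.

The second part consists of $n\ge0$ complete rounds, possibly followed by an incomplete one.
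Suppose that it visits $K\le T'$ distinct cells.
It is determined by their initial contents, for which there are $4^K$ possibilities, and by the parallel edge used at each choice.
Take $k_0$ with
\[
2^{-k_0}\le\varepsilon,\qquad \sum_{k\le k_0}(4k+2)2^{-k}\ge10-\varepsilon .
\]
The complete rounds of level at most $k_0$ take at least $(10-\varepsilon)n-C$ steps.
If $K>k_0$, then the $K$th cell is first reached in some other round, which takes at least $K$ steps.
In either case,
\begin{equation}\label{eq:time}
(10-\varepsilon)n\le T'-K+C .
\end{equation}

If $\val(a_1\cdots a_{k_0})>\alpha$, then the checker halts on every continuation of this word.
By compactness, it does so within some number $k_1\ge k_0$ of steps that works for all such words and continuations.
If $n\ge2^{k_1}$, some complete round has level at least $k_1$, and so $\val(a_1\cdots a_{k_0})\le\alpha$.
The number of choices in the second part is then at most
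\[
\sum_{k\le k_0}a_k\bigl(n2^{-k}+1\bigr)+\bigl(n2^{-k_0}+1\bigr)+1\le(\alpha+\varepsilon)n+C .
\]
The final bound also holds if $n<2^{k_1}$, after enlarging $C$.
By \eqref{eq:time}, there are at most $\beta(T'-K)+C$ choices.
Since $J^\beta\ge4$, the number of possible second parts is at most
\[
\sum_{K\le T'}4^KJ^{\beta(T'-K)+C}\le C(T'+1)J^{\beta T'} .
\]
Summing over $t$ gives $N(T)\le C(T+1)^2J^{\beta T}$.
Apply \eqref{eq:growth} and let $\varepsilon\to0$ to obtain $h(\Sigma)\le(\alpha/10)\log J$.
\qed

\section{Proof of Lemma~\ref{lem:horseshoe}}\label{a:horseshoe}
We build an affine horseshoe, realize it by a smooth equation, and approximate that equation by a polynomial one.

\paragraph{The affine model.}
For each vertex, take a translate of the square $[-2,2]^2$ in $\UH$, with the squares pairwise disjoint.
In each square, use coordinates $(u,v)$ centred at its midpoint.
Choose distinct numbers $a_e\in[-\frac12,\frac12]$, and $\delta\in(0,\frac1{10}]$ so small that they are at least $5\delta$ apart.
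Let $R_e=\{|u-a_e|\le2\delta,\ |v|\le2\}$ in the source square of $e$.
Map it into the target square by
\[
F_e(u,v)=\bigl((u-a_e)/\delta,\ a_e+\delta v\bigr).
\]
The rectangles $R_e$ are pairwise disjoint.
So are their images $F_e(R_e)=\{|u|\le2,\ |v-a_e|\le2\delta\}$.

\paragraph{The smooth equation.}
Join the centre of $R_e$ to the centre of $F_e(R_e)$ by a smooth path in the class $\ell_e$, using the same parameter interval for all $e$.
The graphs of these paths are curves in a three-dimensional space.
After a small perturbation that fixes the endpoints, no two paths occupy the same point at the same time.

Now move all the rectangles by affine maps, in three phases.
First shrink each rectangle about its centre.
Then translate it along its path.
Finally, expand it inside $F_e(R_e)$, by diagonal maps about its new centre, until the total map is $F_e$.
If the rectangles are shrunk enough, they stay pairwise disjoint and avoid $P$ throughout.
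Parametrize this motion smoothly by $t\in[0,2\pi]$, keeping it stationary near both ends.
Extending its velocity with cutoff functions gives a smooth $b:\T\times\C\to\C$ that vanishes near $\T\times P$.
The equation $\dot z=b(t,z)$ satisfies (i), and its period map equals $F_e$ on $R_e$.

\paragraph{The polynomial equation.}
The function $b/\Pi$ is smooth.
Approximate it by a polynomial $w$ in the $C^1$ norm, on a compact neighbourhood of the trajectories just described.
If the approximation is close enough, then (i) holds for $\dot z=\Pi w$.
Moreover, the period map on $R_e$ is $F_e+(g_e,g_e')$, where $g_e$ and $g_e'$ have arbitrarily small supremum norms and Lipschitz constants.
We take all of these to be at most $1/4$, for the maximum norm on $\R^2$.
We also take them so small that the image of $R_e$ meets no square other than the target square of $e$.
Then every itinerary is a path.

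Conversely, fix a bi-infinite path $(e_n)$.
Points $(u_n,v_n)\in R_{e_n}$ form an orbit of the period map exactly when
\[
u_n=a_{e_n}+\delta\bigl(u_{n+1}-g_{e_n}(u_n,v_n)\bigr),\qquad
v_{n+1}=a_{e_n}+\delta v_n+g'_{e_n}(u_n,v_n)
\]
for all $n$.
Since $|u_{n+1}|\le\frac12+2\delta$, the first right-hand side is within distance less than $2\delta$ of $a_{e_n}$.
The second has absolute value less than $2$.
So the right-hand sides define a map from $\prod_nR_{e_n}$ into $\prod_n\operatorname{int}R_{e_n}$.
Its Lipschitz constant in the supremum metric is at most $\delta+\frac14<1$, so it has a unique fixed point.
Finally, the map from paths to $z(0)$ has a closed graph and takes values in a compact set, so it is continuous.
\qed

\section{Proof of Lemma~\ref{lem:guard}}\label{a:guard}
Write the points of $\T\times\R^k$ as $(\varphi,x)$.
Choose a rational $\rho>0$ with $|x|\le\rho/2$ on $K_0$.
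By the Stone--Weierstrass theorem, there is a polynomial $p$ with $|p|\le\frac12$ on $K_0$ and $p\ge2$ on $\{|x|\le2\rho\}\setminus U$.
Put
\[
G_0=p^2+|x|^2/\rho^2-1 .
\]
Then $G_0\le-\frac12$ on $K_0$, and $S=\{G_0\le2\}$ is a compact subset of $U$.
Let $\Lambda\ge1$ bound the absolute value of the derivative of $G_0$ along $Y_0$ on $S$.
Choose an integer $A>\pi^2\Lambda^2$, and set $G=AG_0$.

Suppose that a complete solution has $G_0\ge2$ at some time $t_0$.
Then $G_0\ge1$ on $[t_0,t_0+1/\Lambda]$, so $\dot y\ge y^2+A$ there.
Hence $\arctan(y/\sqrt A)$ increases by at least $\sqrt A/\Lambda>\pi$, which is impossible.
Every complete solution therefore projects into $S$.

Choose $C>0$ with $|G|\le C^2$ on $S$.
Over $S$ we have $\dot y\ge y^2-C^2$.
A solution with $y>C$ then blows up in forward time, and one with $y<-C$ blows up in backward time.
So the complete solutions are exactly those that stay in $S\times[-C,C]$ for all time.
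Their union is closed, and hence compact.

Finally, consider a complete solution of $Y_0$ in $K_0$.
Along it, $\dot y<0$ at $y=0$, and $\dot y\ge0$ at $y=-C$.
The interval $[-C,0]$ is thus forward invariant.
Start $y$ at $0$ at time $-n$, and pass to a convergent subsequence as $n\to\infty$.
The limit is a complete solution over the given one.
\qed

\end{document}
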